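\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\gt}{\tilde g}
\newcommand{\ft}{\tilde f}
\newcommand{\Xt}{\widetilde X}
\newcommand{\gh}{\hat\gamma}
\newcommand{\Rh}{\widehat R}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}
\newcommand{\dm}{\,d\mathfrak m}

\title[Shrinking solitons with cylindrical ends]{Unique continuation at infinity for shrinking Ricci solitons with cylindrical ends}
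\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that two shrinking gradient Ricci solitons whose difference decays to infinite order along a cylindrical end are isometric near infinity. An end is called cylindrical here if its pointed limits at infinity are covered by $N\times\RR^m$, where $N$ is an arbitrary closed shrinking soliton. Neither soliton is assumed to be a product, and no rate of convergence to the cylinder is required. This extends a theorem of Kotschwar and Wang, in which one of the two solitons is a round cylinder.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{shrinker} we mean a Riemannian manifold $(M^n,g)$, $n\ge2$, with a function $f$ such that
\begin{equation}\label{eq:grs}
\Rc+\nabla\nabla f=\frac g2,\qquad R+|\nabla f|^2=f.
\end{equation}
Shrinkers generate self-similar Ricci flows and arise as the blow-up limits of Type I singularities \cite{EMT,Naber}. This paper concerns the problem of recovering a noncompact shrinker from its behavior along one end.

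\subsection{Uniqueness of noncompact shrinkers}
Kotschwar and Wang proved that an asymptotically conical end is determined by its cone \cite{KW1}. In \cite{KW2} they proved that an end which converges faster than every polynomial rate to a round cylinder $\Ss^k\times\RR^{n-k}$ is isometric to an end of that cylinder. The latter result is modeled on a theorem of Wang \cite{Wang} for the mean curvature flow, where examples show that no finite rate suffices; see also the recent work of Liu \cite{Liu}. The proof in \cite{KW2} depends on an explicit triangular structure in the evolution equations for the components of $\nabla\Rm$ near the round cylinder.

Cylinders have since been shown to be isolated among complete shrinkers. For round cylinders this is due to Li--Wang \cite{LW2} and Colding--Minicozzi \cite{CM}, with another proof by Bamler--Lai \cite{BL}. For rigid Einstein cross-sections it is due to Fang--Li \cite{FL}, following Li--Zhang \cite{LZ}. See \cite{Li} for the related uniqueness of tangent flows. These rigidity theorems assume closeness on a large ball about a minimum of $f$, and so do not apply to a single end.

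On closed manifolds, Kotschwar \cite{K2} showed that a normalized Ricci flow which converges to a soliton faster than every exponential rate is self-similar. Daniels-Holgate and Hershkovits \cite{DH} proved a corresponding statement for a \emph{pair} of mean curvature flows with the same compact singularity. Our theorem is likewise a statement about pairs.

\subsection{Shrinkers with cylindrical ends}
A \emph{shrinker end} is a solution $(E,g,f)$ of \eqref{eq:grs} on a noncompact manifold with compact boundary for which $f$ is proper and bounded below. We write $E_a=\{f\ge a\}$ and $|T|_j=\sum_{i\le j}|\nabla^{(i)}T|$.

\begin{definition}\label{def:cyl}
A shrinker end is \emph{cylindrical} if there are $m\ge1$ and a closed simply connected shrinker $(N^{n-m},g_N)$, possibly a point, with the following property. Whenever $f(x_i)\to\infty$, a subsequence of $(E,g,x_i)$ converges in the smooth Cheeger--Gromov sense to a complete manifold whose universal cover is $N\times\RR^m$.

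A tensor $T$ on $E$ is \emph{rapidly decreasing} if $f^l|T|_j$ is bounded for all $j,l\ge0$.
\end{definition}

The definition asks for no rate of convergence and no identification of $E$ with a product. The factor $N$ need not be Einstein, stable, rigid, or integrable. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(E,g,f)$ be a cylindrical shrinker end, and let $(\gt,\ft)$ be a second solution of \eqref{eq:grs} on $E$ such that $\gt-g$ is rapidly decreasing. Then there is a diffeomorphism $\Phi$ from some $E_a$ onto a neighborhood of infinity in $E$ such that $\Phi^*\gt=g$ and $\Phi^*\ft=f$.
\end{theorem}

The setting of \cite{KW2} is the case in which $g$ is exactly a round cylinder. Theorem \ref{thm:main} applies to every product $N\times\RR^m$ with $N$ a closed shrinker, and to the product of $N$ with any asymptotically conical shrinker. For complete shrinkers it has a global consequence.

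\begin{corollary}\label{cor:complete}
Suppose in addition that $(E,g)$ and $(E,\gt)$ are isometric to regions in complete connected shrinkers $M$ and $\widetilde M$. Then the universal covers of $M$ and $\widetilde M$ are isometric. In particular, a complete shrinker which agrees to infinite order with $N\times\RR^m$ along an end has the same universal cover as $N\times\RR^m$.
\end{corollary}

In dimension four, the theorem covers both alternatives in the dichotomy for the scalar curvature studied by Munteanu and Wang \cite{MW1,MW2}.

\begin{corollary}\label{cor:four}
Let $(M^4,g,f)$ be a complete shrinker with bounded scalar curvature, and let $E$ be a component of $\{f\ge a\}$ with $a>\sup R$. If either $R\to0$ or $\liminf R>0$ along $E$, then $E$ is cylindrical, and so Theorem \ref{thm:main} applies to it.
\end{corollary}

One of these alternatives always holds in the K\"ahler case \cite{MW2}. For example, the shrinker of Bamler--Cifarelli--Conlon--Deruelle \cite{BCCD} is neither asymptotically conical nor a product, and its end is determined among all Riemannian shrinkers by its asymptotics to infinite order.

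Two natural problems are not settled here. We do not treat all ends of bounded curvature, since these may have different limits in different directions. Nor do we decide whether a complete shrinker asymptotic to a round cylinder, with no assumption on the rate, must be a quotient of it.

\subsection{Overview of the proof}
We keep the three-step plan of \cite{KW2}: align the soliton vector fields, improve the decay of $h=\gt-g$, and conclude with the PDE--ODE system of \cite{K1}. The second step is carried out by a different method.

\subsubsection{A backward parabolic gauge}
A Carleman estimate with polynomial weights cannot absorb lower order terms that are merely bounded. We therefore use the self-adjointness of the linearized soliton operator, which requires a choice of gauge. DeTurck's gauge cannot be solved for from infinity, so we \emph{reverse the sign} of the gauge-fixing term. The resulting equation has a rapidly decreasing solution. The weighted divergence of the modified tensor then satisfies a coercive equation, whose source is controlled by a positive term in the Carleman estimate. No property of the curvature of $N$ is used.

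\subsubsection{The weights}
As in the classical theory of logarithmic convexity, the coefficients of the operator must vary at an integrable rate along the flow of $\nabla f$. This is immediate on a product. For a general cylindrical end, we prove in Appendix \ref{app} that the end splits locally up to an error $O(f^{-\beta})$. We then build a convex weight from Perelman's entropy of the approximate fibers, using the \L ojasiewicz--Simon inequality of Sun--Wang \cite{SW}.

\section{Normalizing the soliton}

From now on $(E,g,f)$ is a cylindrical end and $X=\nabla f$. All statements are made on $E_a$ for a large $a$, which we increase when necessary. The symbol $o(\cdot)$ refers to the limit $f\to\infty$.

By Definition \ref{def:cyl}, each $|\Rm|_j$ is bounded and the injectivity radius is bounded below near infinity. Thus $\nabla X$ is bounded with all its derivatives, and $Xf=|X|^2=f+O(1)$. Since $\dv X$ is bounded, the volume of $\{f\le a\}$ grows at most polynomially in $a$.

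\begin{lemma}\label{lem:transport}
Let $X'-X$ be rapidly decreasing, and let $\varphi_s$ be the flow of $X'$. For each rapidly decreasing vector field $G$, the equation $[X',V]=G$ has a unique rapidly decreasing solution. It satisfies
\[
|V|_j\le C_j\int_0^\infty e^{C_js}\,|G|_j\circ\varphi_s\,ds,
\]
where $C_j$ does not depend on $G$.
\end{lemma}

\begin{proof}
The field $G_s=\varphi_s^*G$ solves $\partial_sG_s=\nabla_{X'}G_s-\nabla_{G_s}X'$. The commutator $[\nabla,\nabla_{X'}]$ involves only $\nabla X'$ and $\Rm(X',\cdot)$, and the latter is linear in $\nabla\nabla X'$. Gronwall's inequality therefore gives $|G_s|_j\le C_je^{C_js}|G|_j\circ\varphi_s$. Since $f\circ\varphi_s\ge e^{s/2}f$, the integral $V=-\int_0^\infty G_s\,ds$ is a rapidly decreasing solution. Any rapidly decreasing solution has $\varphi_s^*V\to0$, and so is given by this formula.
\end{proof}

The next proposition extends the normalization in \cite[Section 2]{KW2}. The translation used there is replaced by the flow of an almost parallel field.

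\begin{proposition}\label{prop:norm}
In the setting of Theorem \ref{thm:main}, let $\Xt=\widetilde\nabla\ft$. There is a diffeomorphism $\Phi$ from some $E_a$ onto a neighborhood of infinity such that $\Phi^*\Xt=X$ and $\Phi^*\gt-g$ is rapidly decreasing.
\end{proposition}

\begin{proof}
Each point is joined to a fixed level set of $f$ by an integral curve of $X$ of length $O(\sqrt f)$. As $\widetilde\nabla\Xt$ is bounded, $|\Xt|=O(\sqrt f)$. Put $K=\Xt-X$. By \eqref{eq:grs},
\[
\nabla K=g^{-1}\Rc-\gt^{-1}\widetilde{\Rc}+(\nabla-\widetilde\nabla)\Xt,
\]
so $\nabla K$ is rapidly decreasing. It follows that $K$ is bounded and, by the Ricci identity, that $\Rc(K)$ is rapidly decreasing. Hence so are $\Lc_K\gt$ and
\[
[K,\Xt]-\tfrac12K=-\Rc(K)-\nabla_XK.
\]
For $|t|\le2$, the flow $\Theta_t$ of $K$ moves points a bounded distance and has bounded derivatives. Integrating in $t$, we find that $\Theta_{-2}^*\gt-\gt$ and $\Theta_{-2}^*\Xt-(\Xt-K)$ are rapidly decreasing. After pulling back by $\Theta_{-2}$, we may thus assume that $G=\Xt-X$ is rapidly decreasing.

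We finish with Moser's path method. Let $X_t=X+tG$, solve $[X_t,V_t]=G$ by Lemma \ref{lem:transport}, and let $\Phi_t$, $0\le t\le1$, be the flow of $V_t$. Then $\frac d{dt}\Phi_t^*X_t=\Phi_t^*(G+[V_t,X_t])=0$, so $\Phi_1^*\Xt=X$. The fields $V_t$ are rapidly decreasing uniformly in $t$, so $\Phi_1^*\gt-g$ is rapidly decreasing.
\end{proof}

\section{Reduction to a problem of unique continuation}

\subsection{A reformulation of Theorem \ref{thm:main}}
We will prove the following statement in Sections \ref{sec:decay}--\ref{sec:carleman}.

\begin{theorem}\label{thm:red}
Let $(E,g,f)$ be a cylindrical end. If $h$ is rapidly decreasing and $\gt=g+h$ satisfies $2\Rc(\gt)+\Lc_X\gt=\gt$, then $h\equiv0$ on some $E_a$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:complete}, assuming Theorem \ref{thm:red}]
With $\Phi$ as in Proposition \ref{prop:norm}, we get $\Phi^*\gt=g$ and $\Phi^*\Xt=X$ near infinity. The second equation in \eqref{eq:grs} then gives $\Phi^*\ft=f$. Shrinkers are real-analytic \cite{Ivey}, and complete simply connected real-analytic manifolds with isometric open subsets are isometric. This gives the corollary.
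\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:four}]
By \cite{MW1}, $|\Rm|\le CR$, and by \cite{LW1}, $M$ is $\kappa$-noncollapsed. So the Ricci flow generated by $M$ subconverges along every sequence $x_i\to\infty$ in $E$. If $R\to0$, the limits are flat, and we take $N$ to be a point.

Otherwise, $X/|X|$ converges to a parallel gradient field. The limit is then the product of a line with a three-dimensional $\kappa$-solution on which $c\le|t|R\le C$ for all $t<0$. By \cite{Brendle,BDS}, such a $\kappa$-solution is covered by a shrinking sphere or cylinder, since the Bryant soliton and Perelman's solution are of Type II. The bounds on $R$ force its singular time to be $0$. Thus each limit of $(E,g)$ is covered by the shrinker $\Ss^3\times\RR$ or $\Ss^2\times\RR^2$. These have different scalar curvatures and each $E_{a'}$ is connected, so only one of them occurs.
\end{proof}

\subsection{The weights}
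For a function $\psi$, put $\Delta_\psi=\Delta-\nabla_{\nabla\psi}$ and $\dv_\psi=e^\psi\dv e^{-\psi}$. Apart from bounded geometry, we use Definition \ref{def:cyl} only through the next proposition.

\begin{proposition}\label{prop:weights}
There are $b\in(0,1)$ and smooth functions $\psi$, $\sigma$, and $\epsilon>0$ on some $E_a$ such that, with
\[
\rho=f-\psi,\qquad Y=\nabla\rho,\qquad H=\nabla\nabla\rho,
\]
the following hold.
\begin{enumerate}
\item[(a)] Each $|\psi|_j$ is bounded, $\epsilon=o(1)$, $f^{-b}=o(\epsilon)$, and $|\nabla\epsilon|\le C\epsilon$.
\item[(b)] $H\ge-o(\epsilon)g$, and $|\nabla H|+|\nabla_Y\Rm|+|\Delta_\psi\rho-\frac m2|_1=o(\epsilon)$.
\item[(c)] $Y\sigma=1+o(1)$, $YY\sigma\ge\epsilon$, and $|\nabla\sigma|_2+|\nabla(Y\sigma)|=O(f^{-2b})$.
\end{enumerate}
\end{proposition}

On the product $N\times\RR^m$, we may take $\psi$ to be the potential of $N$. Then $\rho=|z|^2/4$ for $z\in\RR^m$, and the choices $\sigma=\log\rho+\rho^{-1/8}$, $\epsilon=\rho^{-1/8}/64$, and $b=1/4$ work. The general case is proved in Appendix \ref{app}.

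We record some consequences. First, $|Y|^2=(1+o(1))\rho$ and $X\sigma=1+o(1)$, so that $\sigma=(1+o(1))\log f$. Next, $\Delta_f=\Delta_\psi-\nabla_Y$ and $\Rc+\nabla\nabla\psi=\frac12g-H$. The Bochner formula reads
\[
\Delta_\psi Y=\dv_\psi H=\nabla\Delta_\psi\rho+(\tfrac12-H)Y.
\]
Together with (b) and the Ricci identity for $Y$, it gives
\begin{equation}\label{eq:Y}
|\Rm(Y,\cdot)|+|(\tfrac12-H)Y|+|(\Delta_f+\tfrac12)Y|=o(\epsilon).
\end{equation}
We will use the measure $d\mathfrak m=e^{-\psi}d\mu_g$ and the norms $\|u\|_\phi^2=\int|u|^2e^{2\phi}\dm$. We omit the subscript when $\phi=0$.

\section{Exponential decay and a backward parabolic gauge}\label{sec:decay}

In this section we prove the following estimate.

\begin{theorem}\label{thm:decay}
If $h$ is as in Theorem \ref{thm:red}, then $|h|_j\le C_j\exp(-f^{b/4})$ for every $j$.
\end{theorem}

\subsection{The linearized equation}
For a symmetric two-tensor $u$, let
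\[
Lu=\Delta_fu+2\Rm(u),\qquad W(u)=\dv u-\tfrac12\nabla\operatorname{tr}u,
\]
with the convention $\Rm(g)=\Rc$. We identify vector fields and one-forms using $g$. On any shrinker,
\begin{equation}\label{eq:comm}
L(\Lc_Vg)=\Lc_{(\Delta_f+\frac12)V}\,g,\qquad \dv_fLu=(\Delta_f+\tfrac12)\dv_fu;
\end{equation}
see \cite{CM}. Subtracting the soliton equations for $g$ and $\gt$ and linearizing the Ricci tensor, we obtain
\begin{equation}\label{eq:h}
Lh=\Lc_{W(h)}g+Q,\qquad |Q|_1\le C|h|_3^2.
\end{equation}

The following Carleman estimate is proved in Section \ref{sec:carleman}. We write $(H\cdot\nabla u)_i=H_{ij}\nabla_ju$.

\begin{theorem}\label{thm:carl1}
There are constants $a_0$ and $C$ such that, if $a\ge a_0$, $1\le\alpha\le a^b$, and $\phi=\alpha\sigma$, then
\[
\alpha\|\epsilon^{1/2}u\|_\phi^2+\|H\cdot\nabla u\|_\phi^2\le C\|Lu\|_\phi^2
\]
for every rapidly decreasing symmetric two-tensor $u$ supported in the interior of $E_a$.
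\end{theorem}

\subsection{The gauge}
Define
\[
\Mc u=Lu-2\Lc_{\dv_\psi u}\,g,\qquad \Dc V=2\dv_\psi\Lc_Vg-(\Delta_f+\tfrac12)V.
\]
Commuting derivatives gives
\[
\Dc V=\Delta_\psi V+2\nabla\dv_\psi V+\nabla_YV+(\tfrac12-2H)V.
\]
Thus $\Dc$ is strongly elliptic, and its drift has the sign opposite to that of $\Delta_f$. If $|\nabla\phi|\le2$ and there are no boundary terms, integration by parts gives
\begin{equation}\label{eq:energy}
-\int\langle\Dc V,V\rangle e^{2\phi}\dm\ge\int\Big(\tfrac12|\nabla V|^2+(Y\phi-C_0)|V|^2\Big)e^{2\phi}\dm,
\end{equation}
where $C_0$ does not depend on $\phi$.

\begin{lemma}\label{lem:gauge}
There is a rapidly decreasing vector field $V$ such that $u=h+\Lc_Vg$ satisfies
\begin{equation}\label{eq:u}
\Mc u=Q,\qquad [X,V]=W(u)-2\dv_\psi u.
\end{equation}
\end{lemma}

\begin{proof}
We first solve $\Dc V=G$ for $G=W(h)-2\dv_\psi h$. Let $l_0=2C_0+2$ and $\phi_l=l_0\log f+l\log(f+l^2)$. There is an $a$ such that $|\nabla\phi_l|\le2$ and $Y\phi_l\ge C_0+1$ on $E_a$ for \emph{all} $l\ge0$. By \eqref{eq:energy} and the Fredholm alternative, the Dirichlet problem on $\{a\le f\le a'\}$ has a unique solution. It satisfies $\|V\|_{\phi_l}\le\|G\|_{\phi_l}$ for every $l$. Letting $a'\to\infty$ along a subsequence, we obtain a solution on $E_a$ with the same bounds. Interior elliptic estimates on balls of radius $f^{-1/2}$ lose only powers of $f$, so $V$ is rapidly decreasing.

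The equation $\Dc V=G$ says that
\[
2\dv_\psi u=W(h)+(\Delta_f+\tfrac12)V.
\]
With \eqref{eq:comm} and \eqref{eq:h}, this gives $\Mc u=Q$. Also $W(h)=W(u)-\Delta V-\Rc(V)$ and $\nabla_VX=\frac12V-\Rc(V)$. So the right side above equals $W(u)-[X,V]$.
\end{proof}

\begin{proposition}\label{prop:M}
There are constants $a_0$, $\alpha_0$, and $C$ such that, if $a\ge a_0$, $\alpha_0\le\alpha\le a^b$, and $\phi=\alpha\sigma$, then
\[
\|\epsilon^{1/2}u\|_\phi^2\le C\big(\|\Mc u\|_\phi^2+\|\nabla\Mc u\|_\phi^2\big)
\]
for every $u$ as in Theorem \ref{thm:carl1}.
\end{proposition}

\begin{proof}
Let $Z=\dv_\psi u=\dv_fu+u(Y)$. By \eqref{eq:comm},
\begin{align*}
\dv_\psi Lu&=(\Delta_f+\tfrac12)\big(Z-u(Y)\big)+(Lu)(Y)\\
&=(\Delta_f+\tfrac12)Z-2H_{ij}\nabla_iu_{j\,\cdot}-u\big((\Delta_f+\tfrac12)Y\big)+2\Rm(u)(Y).
\end{align*}
Substituting $Lu=\Mc u+2\Lc_Zg$ and using \eqref{eq:Y}, we get
\[
|\Dc Z|\le C\big(|H\cdot\nabla u|+\epsilon|u|+|\Mc u|_1\big).
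\]
Let $I$ be the left side in Theorem \ref{thm:carl1}, and let $J=\|\Mc u\|_\phi^2+\|\nabla\Mc u\|_\phi^2$. For large $a_0$ and $\alpha_0$, we have $|\nabla\phi|\le1$ and $Y\phi-C_0\ge\alpha/2$ on $E_a$. Then \eqref{eq:energy} gives
\[
\alpha\|\nabla Z\|_\phi^2\le\|\Dc Z\|_\phi^2\le C(I+J).
\]
Theorem \ref{thm:carl1} gives $I\le C(\|\nabla Z\|_\phi^2+J)$. Hence $I\le CJ$ if $\alpha_0$ is large.
\end{proof}

\subsection{The induction argument}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Let $u$ and $V$ be as in Lemma \ref{lem:gauge}. Fix $l\ge\max\{\alpha_0,2C_4+2\}$, where $C_4$ is from Lemma \ref{lem:transport} with $X'=X$. Take $l$ so large that $e^{-l\sigma/5}$ is integrable and at most $\epsilon$ near infinity. For $t$ large and $\alpha\ge l$, put
\[
w=w_{\alpha,t}=e^{-lt-\alpha(\sigma-t)},
\]
so that $w\le e^{-l\sigma}$ on $\{\sigma\ge t\}$. Consider the assertion
\begin{equation}\label{eq:ind}
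|h|_3\le w_{\alpha,t}\quad\text{on }\{\sigma\ge t\}.
\end{equation}
It holds for $\alpha=l$ and all large $t$, since $h$ is rapidly decreasing. We claim that if it holds for $\alpha$, and $2\alpha\le e^{bt/2}$, then it holds for $3\alpha/2$. The constants below are independent of $\alpha$ and $t$.

Let $\chi$ be a fixed function of $\sigma-t$ which vanishes for $\sigma\le t-2$ and equals one for $\sigma\ge t-1$. Its support lies in the interior of $E_a$ for $a=e^{t/2}$. Proposition \ref{prop:M}, with parameter $1.9\alpha$, gives
\[
\int\epsilon|\chi u|^2w^{-3.8}\dm\le C\int|\Mc(\chi u)|_1^2\,w^{-3.8}\dm.
\]
On $\{t-2\le\sigma\le t\}$ we have $w\ge e^{-lt}$. As $u$ is rapidly decreasing, this region contributes a bounded amount to the right side. On $\{\sigma\ge t\}$, the integrand is at most $Cw^{0.2}\le Ce^{-l\sigma/5}$, by \eqref{eq:h}, \eqref{eq:u}, and \eqref{eq:ind}. So the right side is at most $C$.

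The functions $w$ and $\epsilon$ vary by bounded factors on the unit ball about any $x\in\{\sigma\ge t\}$, and $\chi=1$ there. Hence $\|u\|_{L^2(B(x,1))}\le Cw(x)^{1.8}$. All derivatives of $u$ are bounded, so interpolation gives $|u|_5\le Cw^{1.7}$ on $\{\sigma\ge t\}$.

The flow $\varphi_s$ of $X$ preserves this set, and $w\circ\varphi_s\le e^{-ls/2}w$. By \eqref{eq:u} and Lemma \ref{lem:transport}, $|V|_4\le Cw^{1.7}$. Therefore, for $t$ large,
\[
|h|_3=|u-\Lc_Vg|_3\le Cw^{1.7}\le w^{1.5}\le w_{3\alpha/2,t}
\]
on $\{\sigma\ge t\}$. This proves the claim.

By induction, \eqref{eq:ind} holds with some $\alpha\ge\frac12e^{bt/2}$. Evaluating on $\{\sigma=t+1\}$ for each large $t$ gives $|h|\le\exp(-f^{b/3})$ near infinity. The bounds on the derivatives follow by interpolation.
\end{proof}

\section{Backward uniqueness}\label{sec:bu}

Fix $\delta=b/5$. For $\alpha\ge1$, let $\phi=\phi_\alpha(\rho)$ be an increasing solution of
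\begin{equation}\label{eq:phi}
\phi'+(\phi')^2=\alpha\rho^{\delta-1}.
\end{equation}
Then $\sqrt\alpha/2\le\rho\phi'\le\alpha\rho^\delta$ for $\rho\ge1$. In particular $\phi\le C_\alpha\rho^\delta$. The following estimates are proved in Section \ref{sec:carleman}.

\begin{theorem}\label{thm:carl2}
For each tensor bundle there are constants $a_0$, $\alpha_0$, and $C$ such that, if $\alpha\ge\alpha_0$ and $\phi=\phi_\alpha$, then
\[
\alpha\|u\|_\phi^2+\|\nabla u\|_\phi^2\le C\|\Delta_fu\|_\phi^2,\qquad \alpha\|u\|_\phi^2\le C\|\nabla_Xu\|_\phi^2
\]
for every smooth section $u$ supported in the interior of $E_{a_0}$ with $|u|_2=O(\exp(-f^{b/4}))$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:red}]
Following \cite{K1}, let $A=\widetilde\nabla-\nabla$ and
\[
\mathbf S=(\widetilde{\Rm}-\Rm,\ \widetilde\nabla\widetilde{\Rm}-\nabla\Rm),\qquad \mathbf T=(h,A,\nabla A).
\]
We claim that
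\begin{equation}\label{eq:sys}
|\Delta_f\mathbf S|\le C(|\mathbf S|+|\mathbf T|),\qquad |\nabla_X\mathbf T|\le C(|\mathbf S|+|\nabla\mathbf S|+|\mathbf T|).
\end{equation}
Both metrics satisfy $\Lc_Xg=g-2\Rc$, with the same $X$. So $(\Lc_X-\Delta)(\Rm,\nabla\Rm)$ is a universal polynomial in $g$, $g^{-1}$, $\Rm$, and $\nabla\Rm$, and likewise for $\gt$. Applied to a tensor with bounded derivatives, $\widetilde\Delta-\Delta$ is $O(|\mathbf T|)$. The operator $\Lc_X-\nabla_X$ is bounded and of order zero. Subtracting the two equations gives the first inequality. The second follows from
\begin{gather*}
\Lc_Xh=h-2(\widetilde{\Rc}-\Rc),\qquad \Lc_XA=\gt^{-1}*\widetilde\nabla\widetilde{\Rc}-g^{-1}*\nabla\Rc,\\
\Lc_X\nabla A=\nabla\Lc_XA+\nabla\Rc*A,
\end{gather*}
where the two contractions in the formula for $\Lc_XA$ are the same.

Fix a large $a$ and a cutoff $\chi$ which vanishes for $\rho\le a$ and equals one for $\rho\ge a+1$. By Theorem \ref{thm:decay}, we may apply Theorem \ref{thm:carl2} to $\chi\mathbf S$ and $\chi\mathbf T$. With $I=\|\chi\mathbf S\|_\phi^2+\|\chi\mathbf T\|_\phi^2$, we obtain from \eqref{eq:sys} that
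\begin{align*}
\alpha\|\chi\mathbf S\|_\phi^2+\|\nabla(\chi\mathbf S)\|_\phi^2&\le CI+Ce^{2\phi(a+1)},\\
\alpha\|\chi\mathbf T\|_\phi^2&\le CI+C\|\nabla(\chi\mathbf S)\|_\phi^2+Ce^{2\phi(a+1)}.
\end{align*}
For large $\alpha$ it follows that $I\le Ce^{2\phi(a+1)}$. Hence
\[
\int_{\{\rho\ge a+2\}}|h|^2\dm\le Ce^{2\phi(a+1)-2\phi(a+2)}\le Ce^{-\sqrt\alpha/(a+2)}.
\]
Letting $\alpha\to\infty$ completes the proof.
\end{proof}

\section{The Carleman estimates}\label{sec:carleman}

\subsection{An integral identity}
Given a function $\phi$, put $B=Y+2\nabla\phi$ and $\Ac=\nabla_B+\frac12\dv_\psi B$. Then
\begin{equation}\label{eq:conj}
e^\phi\Delta_fe^{-\phi}=\Delta_\psi+Y\phi+|\nabla\phi|^2+\tfrac12\Delta_\psi\rho-\Ac.
\end{equation}
Let $\Sc=\Delta_\psi+U$, where $U$ is a symmetric bundle endomorphism. Integrating by parts in the cross term, we find
\begin{multline}\label{eq:id}
\|\Sc v-\Ac v\|^2=\|\Sc v\|^2+\|\Ac v\|^2+\int\Big(2\nabla_iB_j\langle\nabla_iv,\nabla_jv\rangle+\langle(\nabla_BU)v,v\rangle\\
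+2\langle\Rm(e_i,B)v,\nabla_iv\rangle+\langle\nabla_{\nabla\dv_\psi B}v,v\rangle\Big)\dm.
\end{multline}
For any function $q$, we also have
\begin{equation}\label{eq:grad}
\int q|\nabla v|^2\dm=\int\Big(q\langle Uv,v\rangle-q\langle\Sc v,v\rangle-\langle\nabla_{\nabla q}v,v\rangle\Big)\dm.
\end{equation}
Below, $v=e^\phi u$, and the assumed decay justifies these identities. All error terms $o(\cdot)$ are uniform in $\alpha$.

\subsection{The estimate which implies exponential decay}

\begin{proof}[Proof of Theorem \ref{thm:carl1}]
Since $\alpha\le f^b$ on $E_a$, Proposition \ref{prop:weights} gives $|\nabla\phi|_2+|\nabla(Y\phi)|=o(\epsilon)$. Take $U=2\Rm+Y\phi+m/4$. By \eqref{eq:conj},
\[
|e^\phi Lu-(\Sc v-\Ac v)|\le o(\epsilon)|v|.
\]
Proposition \ref{prop:weights} and \eqref{eq:Y} also give
\[
\nabla B=H+o(\epsilon),\qquad \nabla_BU\ge\alpha\epsilon-o(\epsilon),\qquad |\Rm(\cdot,B)|+|\nabla\dv_\psi B|=o(\epsilon).
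\]
Since $-o(\epsilon)g\le H\le Cg$, we have $H^2\le CH+o(\epsilon)g$. So \eqref{eq:id} yields
\[
\|\Sc v-\Ac v\|^2\ge\|\Sc v\|^2+\int\Big(c|H\cdot\nabla v|^2+\alpha\epsilon|v|^2-o(\epsilon)\big(|v|^2+|\nabla v|^2\big)\Big)\dm.
\]
By \eqref{eq:grad} with $q=\epsilon$, and the bounds $|U|\le C\alpha$ and $|\nabla\epsilon|\le C\epsilon$,
\[
\int\epsilon|\nabla v|^2\dm\le\|\Sc v\|^2+C\alpha\int\epsilon|v|^2\dm.
\]
All the errors can therefore be absorbed if $a_0$ is large. It remains to note that $|e^\phi H\cdot\nabla u-H\cdot\nabla v|\le o(\epsilon)|v|$.
\end{proof}

\subsection{The estimates which imply backward uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:carl2}]
Let $q=1+2\phi'=(1+4\alpha\rho^{\delta-1})^{1/2}$, so that $B=qY$. We have $\rho|q'|\le q/2$ and $\rho^2|q''|\le Cq$. Take
\[
U=Y\phi+|\nabla\phi|^2=\alpha\rho^{\delta-1}|Y|^2.
\]
Then $U\ge\alpha/2$ and $1\le q\le3U$. By \eqref{eq:Y}, $Y|Y|^2=(1+o(1))|Y|^2$, so $BU=(\delta+o(1))qU$. Moreover,
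\[
\nabla B=qH+q'Y\otimes Y,\qquad \dv_\psi B=q\Delta_\psi\rho+q'|Y|^2=O(q),
\]
and $|\nabla\dv_\psi B|+|\Rm(\cdot,B)|=o(q)$. The term containing $q'$ in \eqref{eq:id} is controlled by
\[
2|q'||\nabla_Yv|^2\le\frac{|\nabla_Bv|^2}{q\rho}\le o(1)\big(|\Ac v|^2+q|v|^2\big).
\]
For $a_0$ large, we conclude that
\[
\|\Sc v-\Ac v\|^2\ge\|\Sc v\|^2+\int q\Big(\frac\delta2U|v|^2-o(1)|\nabla v|^2\Big)\dm.
\]
Since $|\nabla q|\le q\le3U$, \eqref{eq:grad} gives $\int q|\nabla v|^2\dm\le\|\Sc v\|^2+C\int qU|v|^2\dm$. Combining these inequalities with \eqref{eq:conj}, we get
\[
\int\big(U|v|^2+|\nabla v|^2\big)\dm\le C\|\Delta_fu\|_\phi^2+C\|v\|^2.
\]
The last term is absorbed when $\alpha$ is large. The first estimate follows, since $|\nabla\phi|^2\le U$.

For the second, use the identity
\[
\int(2X\phi+\dv_\psi X)|u|^2e^{2\phi}\dm=-2\int\langle\nabla_Xu,u\rangle e^{2\phi}\dm.
\]
Here $\dv_\psi X=\Delta_\psi\rho+\Delta_\psi\psi$ is bounded and $X\phi\ge\sqrt\alpha/4$. The Cauchy--Schwarz inequality finishes the proof.
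\end{proof}

\appendix
\section{Constructing the weights}\label{app}

This appendix proves Proposition \ref{prop:weights}. Put $d=m-1$. Let $\psi_N$ be the potential of $N$, let $\Psi_s$ be the flow of $\nabla\psi_N$, and let $L_N=\Delta_{\psi_N}+2\Rm$ act on all two-tensors on $N$. Inner products on $N$ are weighted by $e^{-\psi_N}$. Since $N$ is closed and simply connected, it has no nonzero parallel vector field. Thus $\Delta_{\psi_N}$ is negative definite on vector fields.

\subsection{The flow of the level sets}
Use the flow of $fX/|X|^2$ to identify a neighborhood of infinity with $\Sigma\times[s_0,\infty)$, where $\Sigma$ is closed and $f=e^s$. Then
\[
g=\gamma_s+f^2|X|^{-2}ds^2,\qquad X=(1-R/f)\,\partial_s.
\]
\emph{For tensors on $\Sigma$ or $N$, the symbols $O(\cdot)$ and $o(\cdot)$ will include all spatial derivatives}, with constants depending on the order.

Let $\nu=X/|X|$. The tensors $ds$, $\nabla\nu$, and $\Rm(\nu,\cdot)$ are $O(e^{-s/2})$ with all their derivatives; for the last, recall that $\Rm(X,\cdot)$ is linear in $\nabla\Rc$. So the Gauss equation gives
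\begin{equation}\label{eq:flow}
\partial_s\gamma=\gamma-2\Rc(\gamma)+O(e^{-s/2}).
\end{equation}
All mixed derivatives $\nabla^{(j)}\partial_s^i\gamma$ are bounded, since each $\Lc_X^ig$ is a polynomial in the curvature and its derivatives.

For any $s_i\to\infty$ and $x_i\in\Sigma$, the families $(\Sigma,\gamma_{s_i+s},x_i)$ subconverge to a complete eternal solution of $\partial_s\gamma=\gamma-2\Rc$ with bounded curvature. The product of each time slice with a line is a limit of $(E,g)$. By Definition \ref{def:cyl} and uniqueness for the Ricci flow \cite{CZ}, the universal cover of the limit is
\begin{equation}\label{eq:model}
\big(N\times\RR^d,\ \Psi_s^*g_N+e^sdy^2\big).
\end{equation}
We always lift limits to this \emph{model}, and we write $P_N$ for its projection onto $TN$.

Let $D_s$ be the time derivative relative to evolving orthonormal frames, so that $D_s\gamma=0$, and let $\Box=D_s-\Delta_\gamma$. On tensors with bounded derivatives,
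\begin{equation}\label{eq:box}
\Box\nabla_i=\nabla_i\Box-\tfrac12\nabla_i+2\Rm(e_i,e_j)\nabla_j+O(e^{-s/2}).
\end{equation}
Here the terms in $\nabla\Rc$ cancel by the second Bianchi identity.

\subsection{An almost parallel splitting}

\begin{lemma}\label{lem:P}
For large $s$ there is a family $P$ of orthogonal projections of $T\Sigma$ which converges to $P_N$ in every limit and solves
\begin{equation}\label{eq:P}
\Box P=2(2P-1)\nabla_iP\,\nabla_iP.
\end{equation}
\end{lemma}

\begin{proof}
Since $N$ is real-analytic, its holonomy algebra at each point is generated by the curvature and its derivatives there. By compactness, the quadratic form $v\mapsto\sum_{j\le J}|(\nabla^{(j)}\Rm)(\cdot,\cdot)v|^2$ is positive definite on $TN$ for some $J$. The same form on $(\Sigma,\gamma_s)$ thus has $d$ eigenvalues tending to zero, while the others are bounded below. Let $P_0$ be the spectral projection for the latter. It converges to $P_N$ in every limit.

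Equation \eqref{eq:P} is the harmonic map heat flow for sections of the Grassmann bundle. Solve it with $P=P_0$ at a time $s_1$. While $|P-P_0|_1\le1$, the solution continues and has uniformly bounded derivatives.

Consider a solution $P_N+\xi$ on the model which is either ancient or initially equal to $P_N$, and let $\vartheta=\sup|\xi|_1$. As $P^2=P$, the diagonal blocks of $\xi$ are at most $C\vartheta^2$ in $C^1$. The off-diagonal block is a $d$-tuple of vector fields tangent to $N$, and $|\Box\xi|\le C\vartheta^2$. On such fields, the solution operator of $\Box$ over a time $\tau$ is, up to $\Psi_s$, the product of $e^{\tau\Delta_{\psi_N}}$ with a Euclidean heat operator. Its norm from $C^0$ to $C^1$ is at most $C\tau^{-1/2}e^{-c\tau}$. Duhamel's formula gives $\vartheta\le C\vartheta^2$. So there is $\vartheta_0\in(0,1)$ such that $\vartheta\le\vartheta_0$ implies $\xi=0$.

Suppose that $|P-P_0|_1$ reached $\vartheta_0$ for a sequence $s_1\to\infty$. A limit based at the first such points would contradict the preceding paragraph. So for large $s_1$ the solution exists for all $s\ge s_1$, with $|P-P_0|_1\le\vartheta_0$. The same argument shows that all its limits equal $P_N$.
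\end{proof}

Call $\ker P$ \emph{horizontal} and its orthogonal complement \emph{vertical}. Put $T=\nabla P$, and let $\Rh$ be the purely horizontal part of $\Rm(\gamma)$. By the Ricci identity for $P$ and the first Bianchi identity, every component of $\Rm(\gamma)$ with a horizontal index is a linear combination of components of $\nabla T$ and $\Rh$. By \eqref{eq:box} and the evolution equation of the curvature,
\begin{equation}\label{eq:T}
\Box T_i=-\tfrac12T_i+2[\Rm(e_i,e_j),T_j]+\mathcal E,\qquad \Box\Rh=-\Rh+\mathcal E.
\end{equation}
Here $\mathcal E$ denotes terms of the form $o(1)*(T,\nabla T,\Rh)+O(e^{-s/2})$. In the second equation we used that both factors of each quadratic curvature term carry horizontal indices.

\begin{lemma}\label{lem:chart}
Suppose that $T$, $\Rh$, and $e^{-s/2}$ are $O(\omega)$ on $\Sigma\times[t-1,t+1]$, where $t\to\infty$ and $\omega\to0$. For each $x\in\Sigma$ there is a local diffeomorphism $F:N\times B_2^d\to\Sigma$ with $x\in F(N\times\{0\})$ such that, for $|s-t|\le1$,
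\[
F^*P=P_N+O(\omega),\qquad F^*\gamma_s=\gh_s+e^{s-t}dy^2+O(\omega).
\]
Here $\gh_s=\Psi_{s-t}^*g_N+o(1)$ is the metric induced on $N\times\{0\}$.

Call the immersions $F(\cdot,y)$, $|y|\le1$, \emph{leaves}. If leaves of two such charts pass through a common point, then at any common time their induced metrics agree up to a diffeomorphism and an error $O(\omega^2)$.
\end{lemma}

\begin{proof}
Convergence to the model gives a local diffeomorphism from $N\times\overline B{}^d_4$ under which $(\gamma_t,P)=(g_N+dy^2,P_N)+o(1)$. We work on this fixed simply connected domain.

The induced connection on $\ker P$ is $o(1)$-close to the trivial one and has curvature $O(\omega)$. Put it in Coulomb gauge with the Neumann boundary condition, as in \cite{Uh}. The first cohomology vanishes, so the elliptic estimate for $d+d^*$ shows that the connection form is $O(\omega)$. Thus $\ker P$ has an orthonormal frame $V_a$ with $\nabla V_a=O(\omega)$. By the Hodge decomposition, $V_a=\nabla u_a+O(\omega)$ for functions $u_a$ vanishing at the chosen preimage of $x$.

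The common zero set of the $u_a$ is a small graph over $N$. Define $F(\cdot,y)$ by applying the time-one flow of $y^a\nabla u_a$ to this graph. This flow preserves $\gamma_t$ and each $\nabla u_a$ up to $O(\omega)$, which gives the assertions at time $t$. They persist for $|s-t|\le1$, because $\partial_sP$, $\nabla P$, and the components of $\Rc$ with a horizontal index are $O(\omega)$.

Finally, suppose that a second leaf meets $F(N\times\{y\})$. Paths and homotopies of bounded length in that leaf lift through $F$, since the Euclidean coordinate changes by $O(\omega)$ along the lifts. As $N$ is simply connected, the whole leaf lifts. The lift projects diffeomorphically to $N$, so it is the graph of a function $y+O(\omega)$. The form of $F^*\gamma_s$ gives the last assertion.
\end{proof}

\subsection{The rate of splitting}

\begin{proposition}\label{prop:split}
There is $\beta\in(0,1/4]$ such that $T$ and $\Rh$ are $O(e^{-\beta s})$.
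\end{proposition}

\begin{proof}
Let
\[
\omega(s)=e^{-s/4}+\sup_{\Sigma\times[s,\infty)}\big(|T|+|\Rh|\big).
\]
This decreases to zero. By interior estimates for \eqref{eq:T}, $T$ and $\Rh$ are $O(\omega(s))$ after time $s+1$. It suffices to find $\ell$ such that $\omega(s+\ell)\le\omega(s)/2$ for all $s\ge\ell$.

If there is none, there are $s_i\ge\ell_i\to\infty$ with $\omega(s_i+\ell_i)>\omega_i/2$, where $\omega_i=\omega(s_i)$. For large $i$, choose $x_i$ and $t_i\ge s_i+\ell_i$ at which $|T|+|\Rh|\ge\omega_i/3$.

\smallskip
\emph{Step 1: the limits.} Take any base points at times at least $t_i$. The pair $(T,\Rh)/\omega_i$ subconverges to a bounded eternal solution of \eqref{eq:T} on the model, with $\mathcal E=0$. We use the same letters for the limit. The maximum principle gives $\Rh=0$.

Each $T_i$ is symmetric and off-diagonal. So $T$ is determined by the tensors $T^a_{ik}=\langle T_ie_a,e_k\rangle$, where $e_a=e^{-s/2}\partial_{y^a}$ and $e_k$ is vertical. After pulling back by $\Psi_{-s}$,
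\[
\partial_sT^a=e^{-s}\Delta_yT^a+(L_N-\tfrac12)T^a,
\]
where $L_N$ acts as $\Delta_{\psi_N}$ on the components with $i$ horizontal. Let $c(y,s)$ be the coefficient of an eigentensor with eigenvalue $\lambda$. It is bounded, and $|t|^{\lambda-1/2}c$ solves the heat equation on $\RR^d$ in the time $t=-e^{-s}$. There are three cases.
\begin{itemize}
\item If $\lambda<1/2$, this solution tends uniformly to zero as $t\to-\infty$, so it vanishes.
\item If $\lambda>1/2$, it tends uniformly to zero as $t\to0$, so it vanishes by backward uniqueness for bounded solutions.
\item If $\lambda=1/2$, it is bounded and ancient, so it is constant.
\end{itemize}
Thus each $T^a$ is a fixed two-tensor on $N$ with $L_NT^a=\frac12T^a$.

In particular, $\nabla_iT_a-\nabla_aT_i=0$ in every such limit when $a$ is horizontal. Since also $\Rh=0$, we conclude that, uniformly on $\Sigma\times[t_i,\infty)$,
\begin{equation}\label{eq:mixed}
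\Rm\big(\cdot,(1-P)\cdot,(1-P)\cdot,\cdot\big)=o(\omega_i).
\end{equation}
Apply Lemma \ref{lem:chart} with $\omega=\omega_i$. A leaf has second fundamental form $O(\omega_i)$, and its normal spaces are $O(\omega_i)$-close to $\ker P$. So by \eqref{eq:flow}, \eqref{eq:mixed}, and the Gauss equation, its induced metric satisfies
\begin{equation}\label{eq:leaf}
\partial_s\gh=\gh-2\Rc(\gh)+o(\omega_i)\qquad\text{for }s\ge t_i.
\end{equation}

\smallskip
\emph{Step 2: two leaves which differ in an unstable direction.} In the limit based at $(x_i,t_i)$, some $T^a$ is nonzero. Fix this index $a$. The identity \eqref{eq:box} on $N$ reads $(L_N-\frac12)\nabla V=\nabla\Delta_{\psi_N}V$. Since $\Delta_{\psi_N}$ is invertible on vector fields, $T^a$ and its transpose are orthogonal to every $\nabla V$. The symmetric part $w$ of $T^a$ therefore satisfies $\dv_{\psi_N}w=0$ and $L_Nw=w/2$.

In a chart centered at $(x_i,t_i)$, after passing to a subsequence, we can write
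\[
F^*\gamma_{t_i}=\gh_{t_i}+dy^2+\omega_i(p+o(1)),\qquad F^*P=P_N+\omega_i(\xi+o(1)).
\]
Linearizing the connection gives, for vertical indices $j$ and $k$,
\[
T^a_{jk}=\nabla_j\xi_{ak}-\tfrac12\big(\partial_ap_{jk}+\nabla_jp_{ak}-\nabla_kp_{aj}\big).
\]
Pairing with $T^a$ over $N$ yields $\partial_a\langle p,w\rangle=-2\|T^a\|^2$. Hence the metrics on the leaves $y=0$ and $y=e_a$ differ by $\omega_i(p_0+o(1))$, where $\langle p_0,w\rangle\ne0$.

\smallskip
\emph{Step 3: the two leaves must separate.} Fix a large $r$, and let $\Bc$ be the space of $C^{r,1/2}$ symmetric two-tensors in $\ker\dv_{\psi_N}$. We use the slice construction of Ebin \cite{Ebin}. Apply the implicit function theorem to $\dv_{\psi_N}((\exp V)^*\gh-g_N)=0$, with $V$ orthogonal to the Killing fields. This gives a $C^1$ map $\Pi$ from a $C^{r+3,1/2}$ neighborhood of $g_N$ to $\Bc$ such that $g_N+\Pi(\gh)$ is isometric to $\gh$. Its differential at $g_N$ is the orthogonal projection, and it preserves $C^\infty$ bounds by elliptic regularity. By the slice theorem, a small element $k\in\Bc$ for which $g_N+k$ is isometric to $g_N$ must vanish.

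For small $k\in\Bc$, solve $\partial_s\gh=\gh-2\Rc-\Lc_{\nabla\psi_N}\gh$ for unit time from $g_N+k$, in DeTurck's gauge relative to $g_N$. Let $\Tc(k)$ be the image of the result under $\Pi$. By parabolic smoothing, $\Tc$ is $C^1$ near $0$. It fixes $0$, and $D\Tc(0)=e^{L_N}$ by \eqref{eq:comm}.

Fix a point on the first leaf of Step 2. For each integer $j\ge0$, choose a leaf through this point at time $t_i+j$, using the given leaf when $j=0$. We claim that its metric is isometric to $g_N+k_j$, where $k_0=\Pi(\gh_{t_i})$ and
\begin{equation}\label{eq:orbit}
k_{j+1}=\Tc(k_j)+o(\omega_i),\qquad k_j=o(1),
\end{equation}
uniformly in $j$ as $i\to\infty$.

Indeed, suppose that $k_j$ has been defined and lies in a fixed small ball. Put \eqref{eq:leaf} in DeTurck's gauge and compare it with the exact solution having the same initial value. By linear parabolic estimates, they differ by $o(\omega_i)$ after unit time. Passing to the next leaf costs $O(\omega_i^2)$, by Lemma \ref{lem:chart}. The exact solution is isometric to the one defining $\Tc(k_j)$. Applying $\Pi$ therefore defines $k_{j+1}$ satisfying the first relation in \eqref{eq:orbit}, with uniform $C^\infty$ bounds. Up to and including a first exit from the small ball, every subsequential limit of the $k_j$ as $i\to\infty$ is small and represents a metric isometric to $g_N$. Every such limit is thus zero. So there is no exit, and \eqref{eq:orbit} holds.

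The second leaf gives another such sequence $k_j'$. The differences $v_j=k_j'-k_j$ are bounded and satisfy
\[
v_{j+1}=e^{L_N}v_j+o(\|v_j\|+\omega_i).
\]
Split $\Bc=\Bc^+\oplus\Bc^-$ spectrally, where $\Bc^+$ is spanned by the eigentensors with eigenvalue at least $1/2$. In suitable equivalent norms, the compact operator $e^{L_N}$ expands $\Bc^+$ by at least $e^{1/2}$, and has norm at most some $\Lambda\in(1,e^{1/2})$ on $\Bc^-$. With $A_j=\|v_j^+\|$ and $B_j=\|v_j^-\|+\omega_i$, we obtain
\[
A_{j+1}\ge e^{1/2}A_j-o(A_j+B_j),\qquad B_{j+1}\le\Lambda B_j+o(A_j+B_j).
\]
By Step 2, $B_0\le CA_0$ with $C$ independent of $i$. For large $i$, induction gives $B_j\le CA_j$ and $A_{j+1}\ge\Lambda A_j$ for all $j$. This contradicts the boundedness of $v_j$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:weights}}
Let $\mu$ be Perelman's entropy at scale one for metrics on $N$. We use the following results of Sun and Wang \cite[Lemmas 2.2 and 3.1]{SW}. For $\gh$ in a $C^{r,1/2}$ neighborhood of $g_N$, with $r$ large, the minimizing potential $\hat\psi$ is unique and depends analytically on $\gh$. Put
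\[
S=\Rc(\gh)+\nabla\nabla\hat\psi-\tfrac12\gh.
\]
Then $-S$ is the $L^2$ gradient of $\mu$ for the probability measure proportional to $e^{-\hat\psi}d\mu_{\gh}$. Moreover, for some $\theta\in(0,1/2]$,
\begin{equation}\label{eq:loj}
|\mu(g_N)-\mu(\gh)|^{1-\theta}\le C\|S\|_{L^2}.
\end{equation}
If $N$ is a point, all of these quantities are taken to be zero.

\smallskip
\emph{The function $\psi$.} Take the charts of Lemma \ref{lem:chart} at integer times $t$, with $\omega=e^{-\beta t}$. In each chart, \eqref{eq:flow} gives $\partial_s\gh=\Lc_{\nabla\hat\psi}\gh-2S+O(e^{-\beta s})$. Since $\hat\psi$ and $\mu$ are natural under diffeomorphisms,
\begin{equation}\label{eq:mu}
\partial_s\mu(\gh)=2\|S\|_{L^2}^2+O(e^{-\beta s}),\qquad \big|\partial_s\hat\psi-|\nabla\hat\psi|^2\big|_1\le C\big(\|S\|_{C^{r+1}}+e^{-\beta s}\big).
\end{equation}
Local inverses of the charts transfer $\hat\psi$, $\mu(\gh)$, and $\|S\|^2_{L^2}$ to space-time neighborhoods of a fixed size in $\Sigma\times[s_0,\infty)$. By Lemma \ref{lem:chart}, the transferred functions agree on overlaps up to $O(e^{-\beta s})$.

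Choose a uniformly locally finite partition of unity with bounded derivatives. Use it to glue the functions $\hat\psi$ to a function $\psi$, and the functions $\mu(g_N)-\mu(\gh)+e^{-\beta s/4}$ to a function $z$. All space-time derivatives of $\psi$ and $z$ are bounded, and $z\to0$. The second estimate in \eqref{eq:mu} holds for $\psi$. In each chart,
\[
\zeta^2:=-\partial_sz=2\|S\|_{L^2}^2+\tfrac\beta4e^{-\beta s/4}+O(e^{-\beta s}).
\]
The spatial gradients of $z$ and $\zeta^2$ are $O(e^{-\beta s})$. Integrating from infinity and using \eqref{eq:loj}, we find for large $s$ that
\begin{equation}\label{eq:z}
z\ge\tfrac12e^{-\beta s/4},\qquad z^{1-\theta}\le C\big(\|S\|_{L^2}+e^{-\beta s/8}\big)\le C\zeta.
\end{equation}

\smallskip
\emph{The function $\epsilon$.} Put $\eta=1-z^{\theta/2}$ and $\kappa=(1-3\theta/2)/(1-\theta)\in(0,1)$. By \eqref{eq:z},
\[
\partial_s\eta=\tfrac\theta2z^{\theta/2-1}\zeta^2\ge2c\,\zeta^\kappa
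\]
for some $c>0$. Define $\epsilon=c\,\zeta^\kappa$ and $b=\beta/8$. Then $\epsilon=o(1)$ and $f^{-b}=o(\epsilon)$. Also $|\nabla\log\epsilon|_g\le C(e^{-\beta s}+e^{-s/2})e^{\beta s/4}$, which proves (a). All derivatives of $S$ are bounded, so interpolation gives $S=O(\|S\|_{L^2}^{\kappa'})$ for any $\kappa'\in(\kappa,1)$. Hence $S=o(\epsilon)$.

\smallskip
\emph{Verification of \textup{(b)}.} For a tensor tangent to the level sets with bounded space-time derivatives, the $g$-derivatives and the $\gamma$-derivatives differ by $O(e^{-s/2})$. Computing $H=\frac12g-\Rc-\nabla\nabla\psi$ in the charts, we obtain
\[
H=\tfrac12(g-P)-S+O(e^{-\beta s}),\qquad |\nabla H|_1=o(\epsilon).
\]
Thus $H\ge-o(\epsilon)g$ and $\operatorname{tr}H=m/2+o(\epsilon)$. The contraction of $H$ with any one index of $\Rm$ is also $o(\epsilon)$. Since $\Lc_Yg=2H$, the variation formula for the curvature expresses $\nabla_Y\Rm$ in terms of such contractions and $\nabla\nabla H$. So $\nabla_Y\Rm=o(\epsilon)$. Finally,
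\begin{equation}\label{eq:Ys}
Y=(1+O(e^{-s}))\,\partial_s-\nabla^\gamma\psi,
\end{equation}
where the error is $O(e^{-s})$ with all its space-time derivatives. By \eqref{eq:mu}, $|Y\psi|_1=o(\epsilon)$. As $\Delta_\psi\rho=\operatorname{tr}H-Y\psi$, this proves (b).

\smallskip
\emph{The function $\sigma$.} Solve $\partial_s\sigma=\Delta_\gamma\sigma+\eta$ on $\Sigma$, with constant initial value at a large time. By \eqref{eq:z}, $\nabla^\gamma\eta=O(e^{-\beta s/2})$. The Bochner formula and \eqref{eq:flow} give
\[
(\partial_s-\Delta_\gamma)|\nabla^\gamma\sigma|^2\le-\tfrac12|\nabla^\gamma\sigma|^2+Ce^{-\beta s}.
\]
The maximum principle and interior estimates show that $\nabla^\gamma\sigma=O(e^{-\beta s/2})$. By the equation for $\sigma$, the same bound holds for $\nabla^\gamma\partial_s\sigma$, and
\[
\partial_s\sigma=\eta+O(e^{-\beta s/2}),\qquad \partial_s^2\sigma=\partial_s\eta+O(e^{-\beta s/2}).
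\]
By \eqref{eq:z}, every space-time derivative of $\sigma$ of order one, two, or three is at most $Ce^{\beta s/2}$. With \eqref{eq:Ys}, we obtain $Y\sigma=1+o(1)$ and $YY\sigma\ge2\epsilon-o(\epsilon)\ge\epsilon$. Each unit normal derivative carries a factor $O(e^{-s/2})$, and $\beta\le1/4$. Therefore
\[
|\nabla\sigma|_2+|\nabla(Y\sigma)|=O(e^{-\beta s/2})=O(f^{-2b}).
\]
This proves (c). \qed

\end{document}
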